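\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\ep}{\epsilon}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\loc}{loc}
\setlist[enumerate]{leftmargin=2em}

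\title[Integrality of Ginzburg-Landau min-max varifolds]{Integrality of Ginzburg-Landau min-max varifolds on manifolds with or without boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On an arbitrary compact manifold $M^n$ ($n\geq 3$), we consider solutions of the complex Ginzburg-Landau equation with homogeneous Neumann condition and energy $O(|\log\ep|)$. With no convexity assumption on $\partial M$, we show that the normalized energy splits in the limit into the energy of a harmonic $1$-form and the weight of a rectifiable $(n-2)$-varifold $V$ which is stationary with free boundary. We then prove a sharp bound for the limiting potential energy in terms of $V$, and show that $V$ has integer density wherever equality holds. As a consequence, for $\ep$ in a set of full density there are min-max solutions whose energy concentrates entirely on a non-zero \emph{integral} varifold. This is new for closed manifolds as well. Examples show that general solutions of the Neumann problem can have any density in $\{1\}\cup[2,\infty)$.
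\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and statement of main results}
Throughout, $M^n$ ($n\geq3$) is a compact, connected, smooth Riemannian manifold whose boundary is smooth and may be empty. We write $\bn$ for the inward unit normal and put $m=n-2$. We are concerned with complex-valued solutions of
\begin{equation}\label{GL}
\left\{\begin{array}{rl}
-\Delta u=\ep^{-2}(1-|u|^2)u &\text{ in }M,\\
\partial_{\bn}u=0 &\text{ on }\partial M.
\end{array}\right.
\end{equation}
These are the critical points of
\[
E_\ep(u)=\int_M e_\ep(u)\dvol,\qquad e_\ep(u)=\frac{|\nabla u|^2}{2}+W_\ep(u),\qquad W_\ep(u)=\frac{(1-|u|^2)^2}{4\ep^2}.
\]

Bethuel, Brezis and Orlandi (\cite{bbo}) showed, for a Dirichlet problem in Euclidean domains, that solutions with energy $O(|\log\ep|)$ concentrate on a stationary rectifiable $m$-varifold. Stern (\cite{stern1}, \cite{stern2}) carried this over to closed manifolds, and used a two-parameter min-max construction to find solutions for which the varifold is non-zero. Cheng (\cite[Theorem 1.1]{cheng}) proved the corresponding convergence theorem for \eqref{GL} when $M$ is oriented and $\partial M$ is convex.

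Both authors left open whether the limit varifold is integral (\cite[Remark 1.4]{stern1}, \cite[Remark 1.3(2)]{cheng}). For minimizers it is, by the work of Lin and Rivi\`ere (\cite{lr}). For general solutions in a ball, Pigati and Stern (\cite{ps2}) proved that the density lies in $\{1\}\cup[2,\infty)$ almost everywhere, and that each of these values occurs. A proof of integrality for min-max solutions must therefore use the way they are constructed.

In this paper we show that the potential energy gives a criterion for integrality, and that the min-max construction controls this quantity. Our first theorem removes the convexity and orientability hypotheses from Cheng's theorem, and adds conclusions (3) and (4). We call a $C^1$ vector field on $M$ \emph{admissible} if it is tangent to $\partial M$ along $\partial M$.

\begin{thm}\label{main}
Let $\ep_k\to0$, and let $u_k$ solve \eqref{GL} with $\ep=\ep_k$ and $E_{\ep_k}(u_k)\leq K_0|\log\ep_k|$. Define
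\begin{equation}\label{measures}
\mu_k=\frac{e_{\ep_k}(u_k)}{|\log\ep_k|}\dvol,\qquad \nu_k=2W_{\ep_k}(u_k)\dvol .
\end{equation}
Then there are a closed, countably $m$-rectifiable set $\Sigma\subset M$ with $H^m(\Sigma)<\infty$, a rectifiable varifold $V=(\Sigma,\Theta)$, and a smooth $1$-form $\psi$ with $d\psi=0$, $d^*\psi=0$ and $\psi(\bn)=0$, such that the following hold along a subsequence.
\begin{enumerate}
\item[(1)] $\mu_k\to\frac12|\psi|^2\dvol+\pi\|V\|$ as measures on $M$. The support of $\|V\|$ is $\Sigma$, and $\Theta$ lies between two positive constants.
\item[(2)] $V$ is stationary with free boundary, that is, $\delta V(X)=0$ for all admissible $X$.
\item[(3)] $\nu_k\to\pi\Theta'H^m\llcorner\Sigma$, where $0\leq\Theta'\leq\Theta$ at $H^m$-almost every point of $\Sigma$.
\item[(4)] $\Theta(p)$ is an integer at $H^m$-almost every $p\in\Sigma$ for which $\Theta'(p)=\Theta(p)$. This includes the points of $\Sigma\cap\partial M$.
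\end{enumerate}
In particular, if $\mu_k(M)\leq\nu_k(M)+o(1)$, then $\psi=0$ and $V$ is integral.
\end{thm}

Next we turn to min-max solutions. As in \cite[Section 8]{cheng}, let $\tilde E_\ep$ be obtained from $E_\ep$ by replacing $(1-|u|^2)^2/4$ with $(|u|-1)^2$ where $|u|>1$. With $D\subset\CC$ the unit disk, Stern's min-max value is
\[
c_\ep=\inf_{h\in\Gamma}\max_{w\in\overline D}\tilde E_\ep(h(w)),\qquad
\Gamma=\{h\in C^0(\overline D;W^{1,2}(M;\CC)):\ h(w)\equiv w\text{ for }|w|=1\}.
\]
We say that a measurable set $\cE\subset(0,1)$ has \emph{full density} if
\[
\lim_{S\to\infty}\frac1{\log S}\int_1^S \mathbf 1_{\cE}(e^{-L})\frac{dL}{L}=1 .
\]
Such a set accumulates at $0$.

\begin{thm}\label{minmax}
There are a set $\cE$ of full density and, for each $\ep\in\cE$, a solution $u_\ep$ of \eqref{GL} with $E_\ep(u_\ep)=c_\ep$, with the following property. Every sequence in $\cE$ tending to zero has a subsequence $\{\ep_k\}$ along which
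\[
\frac{e_{\ep_k}(u_{\ep_k})}{\pi|\log\ep_k|}\dvol\to\|V\|,
\]
where $V$ is a non-zero integral $m$-varifold which is stationary with free boundary.
\end{thm}

Finally, integrality can fail for \eqref{GL}, even on a fixed flat manifold with convex boundary.

\begin{thm}\label{example}
Let $M=T^m\times\overline D$, where $T=\RR/2\pi\ZZ$. For each $\theta\in\{1\}\cup[2,\infty)$ there is a sequence as in Theorem \ref{main} for which $\psi=0$ and $V$ is $T^m\times\{0\}$ with multiplicity $\theta$.
\end{thm}

\begin{rmk}
We comment on the scope of these results.
\begin{enumerate}
\item[(1)] The inequality in Theorem \ref{main}(3) is sharp, since equality holds for the solutions of Theorem \ref{minmax}. By Theorem \ref{example}, the hypothesis $\Theta'=\Theta$ in (4) cannot be dropped.
\item[(2)] Theorem \ref{minmax} is not special to $\Gamma$. The same proof applies to any class of compact subsets of $W^{1,2}(M;\CC)$ which is invariant under the negative gradient flows of the $\tilde E_\ep$, and whose min-max values lie between two positive multiples of $|\log\ep|$.
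\item[(3)] We do not prove that \emph{every} sequence of min-max solutions has an integral limit, since both $\ep$ and the critical point at level $c_\ep$ are selected. Nor do we decide whether a bound on the Morse index implies integrality, a question raised in \cite{ps2}.
\end{enumerate}
\end{rmk}

\begin{rmk}
The following works are closest to ours.
\begin{enumerate}
\item[(1)] Chiron (\cite{chiron}) treated the Neumann problem in Euclidean domains by reflection. As noted in \cite[Remark 1.4]{cheng}, the reflected metric is in general only Lipschitz, so the interior theory does not apply to it directly. We rely on the $\eta$-ellipticity theorem of \cite{cheng}, which does not need convexity.
\item[(2)] In two dimensions, the quantization of the potential energy goes back to Brezis, Merle and Rivi\`ere (\cite{bmr}). In higher dimensions, a uniform bound for the potential energy is due to Bethuel, Orlandi and Smets (\cite{bos}), and a form of Theorem \ref{main}(3) with an unspecified constant appears in \cite[Theorem 1.1]{ps2}. The ideas of working near generic slices, and of comparing the potential energy with degrees through the monotonicity formula, are from \cite{ps2}.
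\item[(3)] Stationary integral varifolds are known to exist on closed manifolds by Almgren's theory (\cite{almgren}), and in codimension two also by the gauge-theoretic construction of \cite{ps1}. The point of Theorem \ref{minmax} is that they arise from $E_\ep$ itself.
\item[(4)] The examples in \cite{ps2} are rescalings of the entire helical solutions of \cite{ddmr}, and satisfy no boundary condition. Theorem \ref{example} uses the same helical mechanism, but the solutions are found by minimization.
\end{enumerate}
\end{rmk}

\subsection{Outline of proof}
The argument has four steps.

\vskip 2mm\noindent\textbf{Step 1: The limit varifold.}
In \cite{cheng}, convexity enters through a B\^ochner argument for pointwise gradient bounds. We use instead an $L^4$ estimate for the gradient of the phase, which holds for Lipschitz metrics and hence on the double of $M$. This suffices for conclusions (1) and (2).

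\vskip 2mm\noindent\textbf{Step 2: The inequality $\Theta'\leq\Theta$.}
After a blow-up, the energy concentrates on a plane. Near a generic transversal slice, the vortices form finitely many clusters, which split at finitely many scales. We apply the monotonicity formula to every cluster, as in Allard's proof of the compactness theorem for integral varifolds (\cite{allard72}). Each unit of logarithmic scale then costs at least the potential energy, and there are $|\log\ep|$ such units.

\vskip 2mm\noindent\textbf{Step 3: The case of equality.}
If $\Theta'=\Theta$, the radial derivative term in the monotonicity formula is small at most points and scales. Smallness around $m+1$ points in general position makes the solution almost two-dimensional. A Pohozaev identity then shows that a cluster of degree $\kappa$ carries potential energy $\pi\kappa^2$.

\vskip 2mm\noindent\textbf{Step 4: Differentiating the min-max value.}
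We use Struwe's monotonicity trick (\cite{struwe}). It normally serves to bound the potential energy from above, whereas we need a bound from below. For almost every $\ep$ we find a min-max solution with $2\int_M W_\ep\geq dc_\ep/d|\log\ep|$. Since $c_\ep$ is comparable to $|\log\ep|$, this derivative is close to $c_\ep/|\log\ep|$ for most $\ep$, which forces equality in Step 2.

\subsection{Organization of the paper}
Section 2 fixes notation, and Section 3 contains the local estimates. Step 1 is carried out in Section 4, and Steps 2 and 3 in Section 5. Theorems \ref{minmax} and \ref{example} are proved in Sections 6 and 7, respectively.

\section{Notation and terminology}
\subsection{Basic conventions}
We write $L=L_k=|\log\ep_k|$, and often drop the index $k$ and abbreviate $e=e_\ep(u)$, $W=W_\ep(u)$. Points of $\RR^n$ are written $x=(y,z)\in\RR^m\times\RR^2$, and $P=\RR^m\times\{0\}$. Open balls in $\RR^n$, $\RR^m$ and $\RR^2$ are denoted $B_r$, $B^m_r$ and $D_r$, and $\omega_m=|B^m_1|$. We put $D_vu=v^i\partial_iu$ and $u\times du=u^1du^2-u^2du^1$.

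Closed sets $Z_k$ converge to $Z$ if every point of $Z$ is a limit of points of $Z_k$, and every accumulation point of a sequence $x_k\in Z_k$ lies in $Z$. Any sequence of closed sets has a convergent subsequence.

\subsection{The double}
Let $\hat M$ be the double of $M$, with reflection $\tau$. If $\partial M=\emptyset$, it consists of two copies of $M$. Near $\partial M$ we use Fermi coordinates, in which $\tau$ changes the sign of $x^n$ and the metric is Lipschitz.

A solution of \eqref{GL} satisfies $|u|\leq1$ by the maximum principle. Its even extension is a weak solution on $\hat M$ (\cite[Lemmas 3.1 and 3.3]{cheng}), so it lies in $W^{2,p}$ for all $p<\infty$ and is $C^1$. If $\mu_k\to\mu$ on $M$, the corresponding limit on $\hat M$ is $\mu+\tau_\#\mu$, which equals $2\mu$ on $\partial M$.

\subsection{Controlled sequences}
A dimensional constant $\sigma\in(0,1/4)$ will be fixed in Lemma \ref{novortex}. We put $Z_k=\{|u_k|\leq1-\sigma\}$.

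\begin{defi}
Let $U\subset\RR^n$ be open and let $\ep_k\to0$. Let $g_k$ be metrics on $U$ with $|g_k-I|\leq\sigma$ and bounded Lipschitz constants. Let $u_k$ be weak solutions of $-\Delta_{g_k}u_k=\ep_k^{-2}(1-|u_k|^2)u_k$ with $|u_k|\leq1$, and define $\mu_k,\nu_k$ by \eqref{measures}. The sequence is \emph{controlled} if there are $K,\eta>0$ such that, for all $B_r(x)\subset U$,
\begin{align}
\mu_k(B_r(x))&\leq Kr^m,\label{upper}\\
L_k\,\mu_k(B_r(x))&\geq\big(\eta\log(r/\ep_k)-K\big)r^m\quad\text{if }x\in Z_k.\label{lower}
\end{align}
\end{defi}

Let $\ep_k^a\leq r_k\leq1$ for some $a<1$. The rescaled maps $u_k(x_k+r_k\,\cdot)$, with metrics $g_k(x_k+r_k\,\cdot)$ and parameters $\ep_k/r_k$, again form a controlled sequence. Under this rescaling, $e\dvol$ and $\nu_k$ are pushed forward and multiplied by $r_k^{-m}$.

The rescaling is \emph{slow} if $r_k\to0$ and $\log r_k=o(L_k)$. In that case $|\log(\ep_k/r_k)|/L_k\to1$. If the blow-ups at a point of finitely many limit measures converge, then by a diagonal argument the same limits are attained by a slow rescaling of the sequence.

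\section{Basic properties of solutions}
\subsection{Monotonicity and $\eta$-ellipticity}
Let $u$ be a solution for a metric $g$ with $|g-I|\leq\sigma$ and $\Lip(g)\leq\ell$. Put $T^i_j=e\,\delta^i_j-g^{il}\partial_lu\cdot\partial_ju$. Multiplying the equation by $D_Xu$, where $X$ is a compactly supported Lipschitz vector field, we get
\begin{equation}\label{stress}
\Big|\int T^i_j\,\partial_iX^j\dvol\Big|\leq C\ell\int|X|\,e\dvol .
\end{equation}
Let $|\cdot|_x$ be the norm defined by $g(x)$, and set
\[
\cB_r(x)=\{x':|x'-x|_x<r\},\qquad I(x,r)=r^{-m}\int_{\cB_r(x)}e\dvol .
\]

\begin{lemm}[cf. \cite{cheng}, Proposition 4.1]\label{mono}
If $0<r<R$ and $\cB_R(x)$ lies in the domain, then, with $\nu=2W\dvol$ and $C=C(n)$,
\begin{multline}\label{monoeq}
\exp(C\ell R)\,I(x,R)-\exp(C\ell r)\,I(x,r)\\
\geq\int_r^R\frac{\nu(\cB_t(x))}{t^{m}}\frac{dt}t+\int_{\cB_R(x)\setminus\cB_r(x)}\frac{|D_{x'-x}u|^2}{|x'-x|_x^{n}}\dvol(x').
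\end{multline}
\end{lemm}
\begin{proof}
After an affine change of coordinates, $x=0$ and $g(0)=I$. Let $F(t)=\int_{B_t}e\dvol$. In \eqref{stress} take $X=\zeta(|x'|)x'$, and let $\zeta$ tend to $\mathbf 1_{[0,t]}$. Since $\tr T=me+2W$, for almost every $t$ we obtain
\[
(1+C\ell t)\,tF'-(m-C\ell t)F\geq\nu(B_t)+t^{-1}\int_{\partial B_t}|D_{x'}u|^2\sqrt{\det g}\,dH^{n-1}.
\]
With $C'=(m+1)C$, it follows that $(\exp(C'\ell t)\,t^{-m}F)'$ is at least $t^{-m-1}$ times the right-hand side. Now integrate in $t$.
\end{proof}

We use the $\eta$-ellipticity theorem in the following form. In the interior it goes back to \cite{bbo}.

\begin{thm}[\cite{cheng}, Theorem 5.1 and Corollary 5.6]\label{eta}
Given $\sigma\in(0,1/4)$, there are $\eta,\ep_*,r_*>0$, depending only on $M$ and $\sigma$, with the following property. Let $u$ solve \eqref{GL}, and let $p\in M$, $r\leq r_*$ and $\ep\leq\ep_*r$. If the energy of $u$ in the ball of $M$ with center $p$ and radius $r$ is at most $\eta r^m\log(r/\ep)$, then $|u(p)|>1-\sigma$.
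\end{thm}

The two cited results are local and assume no convexity. To obtain the form above, apply the first to the ball of radius $r/10$ about $p$ if $\dist(p,\partial M)\geq r/10$. Otherwise, apply the second to the Fermi half ball of radius $r/2$ about the nearest boundary point.

Lemma \ref{mono} gives \eqref{upper}, and Theorem \ref{eta} gives \eqref{lower}. Hence \emph{the sequence in Theorem \ref{main} is controlled in a chart around each point of $\hat M$}.

\subsection{Estimates away from the vortices}
The next two lemmas adapt arguments of \cite{bos} to Lipschitz metrics.

\begin{lemm}\label{novortex}
There is $\sigma=\sigma(n)\in(0,1/4)$ for which the following hold.
\begin{enumerate}
\item[(1)] Let $u=\rho e^{i\varphi}$ be a solution on $B_{4r}(x)$ with $1-\sigma\leq\rho\leq1$ and $|g-I|\leq\sigma$. Put $A=r^{-m}\int_{B_{4r}(x)}e$. Then
\[
r^{4-n}\int_{B_{2r}(x)}|\nabla\varphi|^4\leq CA^2,\qquad
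\int_{B_r(x)}\big(|\nabla\rho|^2+W\big)\leq C\frac{\ep^2}{r^2}(1+A)\int_{B_{4r}(x)}e .
\]
\item[(2)] Let $u_k$ be a controlled sequence with $g_k\to g$ uniformly and $Z_k\to Z$. Let $\Omega$ be an open set disjoint from $Z$, and suppose that $a_k^{-1}e$ is bounded in $L^1_{\loc}(\Omega)$, where $1\leq a_k\leq L_k$. Then, along a subsequence, $a_k^{-1/2}d\varphi_k$ and $a_k^{-1/2}u_k\times du_k$ converge in $L^2_{\loc}(\Omega)$ to a closed and co-closed form $\psi$. Moreover, in $L^1_{\loc}(\Omega)$,
\[
a_k^{-1}du_k\otimes du_k\to\psi\otimes\psi,\qquad a_k^{-1}e\to\tfrac12|\psi|^2 .
\]
\end{enumerate}
\end{lemm}
\begin{proof}
For (1), scale so that $r=1$ and put $w=1-\rho$. The equation splits as
\[
\Div(\rho^2\nabla\varphi)=0,\qquad-\Delta w+\ep^{-2}\rho(1+\rho)w=\rho|\nabla\varphi|^2 .
\]
The coefficient matrix of the first equation is within $C(n)\sigma$ of the identity. For small $\sigma$, Meyers' estimate (\cite{meyers}) therefore gives the $L^4$ bound.

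Multiply the second equation by $\zeta^2w$, where $\zeta$ is a cut-off function between $B_1$ and $B_2$. Since $\rho(1+\rho)\geq1$, Young's inequality yields
\[
\int\zeta^2\Big(|\nabla w|^2+\frac{w^2}{\ep^2}\Big)\leq\ep^2\int\zeta^2|\nabla\varphi|^4+4\int w^2|\nabla\zeta|^2 .
\]
As $W\leq w^2/\ep^2\leq4W$, this proves (1).

For (2) we work in a ball. By (1), $|\nabla\rho_k|^2+W\to0$ in $L^1_{\loc}$. Also, after subtracting constants and passing to a subsequence, $f_k=a_k^{-1/2}\varphi_k$ converges to some $f$, weakly in $W^{1,4}_{\loc}$ and strongly in $L^2_{\loc}$. Testing $\Div(\rho_k^2\nabla f_k)=0$ with $\zeta(f_k-f)$ shows that $\nabla f_k\to\nabla f$ in $L^2_{\loc}$. All the assertions follow, with $\psi=df$.
\end{proof}

Combining \eqref{lower} with Lemma \ref{novortex}(2), we get the following.

\begin{coro}\label{dichotomy}
Suppose that a controlled sequence on $U$ satisfies $g_k\to g$ uniformly, $\mu_k\to\mu$ and $Z_k\to Z$. Then $\mu(\overline B_r(x))\geq\eta r^m$ whenever $x\in Z$ and $\overline B_r(x)\subset U$. On $U\setminus Z$, the measure $\mu$ is absolutely continuous.
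\end{coro}

\subsection{A first bound for the potential energy}
For $\delta\in(0,1/2]$, put $r_0=\ep_k^{1-\delta}$. Let $\nu_k^\delta$ be the restriction of $\nu_k$ to the set $\{\dist(\cdot,Z_k)\leq\ep_k^{1-\delta/4}\}$.

\begin{lemm}\label{potential}
For a controlled sequence on $U$ and $U'\Subset U$, the following hold for large $k$.
\begin{enumerate}
\item[(1)] $\nu^\delta_k(A)\leq C_\delta\,\mu_k(\{\dist(\cdot,A)<r_0\})$ for all Borel sets $A\subset U'$.
\item[(2)] $(\nu_k-\nu_k^\delta)(B_r(x))\leq C\ep_k^{\delta/2}L^2r^m$ whenever $B_r(x)\subset U'$ and $r\geq r_0$.
\end{enumerate}
In particular $\nu_k(B_r(x))\leq C_\delta r^m$ for such balls. If $\mu_k\to\mu$, $\nu_k\to\nu$ and $Z_k\to Z$, then $\nu$ is supported on $Z$ and $\nu\leq C\mu$ on $U'$.
\end{lemm}
\begin{proof}
Let $x\in Z_k$ be within $\ep^{1-\delta/4}$ of $A$. By \eqref{monoeq} and \eqref{upper},
\[
\int_{\ep^{1-\delta/4}}^{\ep^{1-\delta/2}}\frac{\nu_k(B_{10t}(x))}{t^m}\frac{dt}{t}\leq CL .
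\]
The interval of integration has logarithmic length $\delta L/4$. It therefore contains a radius $t_x$ with
\[
\nu_k(B_{10t_x}(x))\leq C\delta^{-1}t_x^m\leq C\delta^{-2}\mu_k(B_{t_x}(x)),
\]
where the last step uses \eqref{lower}. The balls $B_{t_x}(x)$ lie within $r_0$ of $A$, and their closures cover the part of $A$ that carries $\nu_k^\delta$. Vitali's covering lemma gives (1).

For (2), put $t=\ep^{1-\delta/4}/4$. Cover the part of $B_r(x)$ outside the neighborhood of $Z_k$ by balls $B_t(x_i)$ centered in that part, such that the $B_{4t}(x_i)$ have bounded overlap. Apply Lemma \ref{novortex}(1), with $A\leq CL$, to each of them. Summing and using \eqref{upper} gives (2).
\end{proof}

\section{Convergence of Ginzburg-Landau solutions I: The limit varifold}

In this section we prove conclusions (1) and (2) of Theorem \ref{main}, following the plan of \cite[Sections 6.3 and 7]{cheng}. Let $T_k=eI-du_k\otimes du_k$. After passing to a subsequence, we have on $M$
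\[
\mu_k\to\mu,\qquad\nu_k\to\nu,\qquad L^{-1}T_k\dvol\to T,\qquad Z_k\to\Sigma,
\]
and $L^{-1/2}u_k\times du_k$ converges weakly in $L^2$ to a form $\psi$. Put $\mu_s=\mu\llcorner\Sigma$. By \eqref{upper} and Corollary \ref{dichotomy}, $\mu_s$ lies between two positive multiples of $H^m\llcorner\Sigma$. In particular $H^m(\Sigma)<\infty$.

\subsection{The regular part}
Apply Lemma \ref{novortex}(2) on $\hat M$ with $a_k=L_k$. It shows that, away from $\Sigma$, we have $d\psi=0$, $\mu=\frac12|\psi|^2\dvol$ and $T=T_\psi\dvol$, where $T_\psi=\frac12|\psi|^2I-\psi\otimes\psi$. The lower bound in Corollary \ref{dichotomy} will identify the support of $\mu_s$ once we know that $\psi$ is bounded.

Testing \eqref{GL} with $ifu_k$ and passing to the limit gives $\int_M\langle\psi,df\rangle=0$ for all $f\in C^\infty(M)$. Since $H^{n-2}(\Sigma)<\infty$, the set $\Sigma$ has zero $2$-capacity (\cite[Section 4.7]{eg}). As $\psi\in L^2$, the equation $d\psi=0$ extends across $\Sigma$.

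Thus $\psi$ is locally the differential of a weak solution of the homogeneous Neumann problem for the Laplacian. Hence it is smooth up to the boundary, with $d\psi=0$, $d^*\psi=0$ and $\psi(\bn)=0$. It follows that $\mu_s$ has support $\Sigma$, that $\Div T_\psi=0$, and that $T_\psi(\bn,X)=0$ on $\partial M$ for admissible $X$.

\subsection{The singular part}
Since $-eI\leq T_k\leq eI$ and $\tr T_k\geq me$, we can write $T=T_\psi\dvol+A\mu_s$, where $A$ is symmetric and
\begin{equation}\label{Abounds}
-I\leq A\leq I,\qquad\tr A\geq m.
\end{equation}
For admissible $X$ we have $\int_M\langle T_k,\nabla X\rangle=0$, and the same identity holds for $T_\psi$. Therefore
\begin{equation}\label{Astationary}
\int\langle A,\nabla X\rangle\,d\mu_s=0 .
\end{equation}

Let $d$ be the distance to $\partial M$, let $Y$ be any smooth vector field, and let $\zeta$ be a cut-off function equal to $1$ near $0$. Take $X=d\,\zeta(d/t)Y$ in \eqref{Astationary} and let $t\to0$. This gives $\int_{\partial M}\langle A\bn,Y\rangle\,d\mu_s=0$, so $A\bn=0$ almost everywhere on $\Sigma\cap\partial M$. In particular $A$ commutes with the reflection at these points.

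Consequently the limit of the stress tensors on $\hat M$ is $T_\psi\dvol+A\hat\mu_s$, where $\hat\mu_s=\mu_s+\tau_\#\mu_s$, and $T_\psi$ and $A$ are extended by reflection. In a chart, this limit has a measure as its divergence, by \eqref{stress}. So does $T_\psi\dvol$, which is piecewise smooth. Hence so does $A\hat\mu_s$.

We now use the following criterion (\cite[Proposition 3.1]{adhr}; see also \cite{as}). Suppose that the divergence of a matrix-valued measure is a measure, that its polar has rank at least $m$ almost everywhere, and that its total variation has positive upper $m$-density almost everywhere. Then the total variation is $m$-rectifiable.

By \eqref{Abounds}, the rank of $A$ is at least $m$. Hence $\Sigma$ is countably $m$-rectifiable, and we may write $\mu_s=\pi\Theta H^m\llcorner\Sigma$. At almost every $p\in\Sigma$, the blow-up of $A\hat\mu_s$ is a positive multiple of $A(p)H^m\llcorner T_p\Sigma$, and it is divergence-free. Thus the range of $A(p)$ lies in $T_p\Sigma$. By \eqref{Abounds}, $A(p)$ is the orthogonal projection onto $T_p\Sigma$. Now \eqref{Astationary} says that $V=(\Sigma,\Theta)$ is stationary with free boundary. This proves (1) and (2).

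\section{Convergence of Ginzburg-Landau solutions II: The potential energy}

\subsection{Reduction to a flat limit}
\begin{defi}
A controlled sequence on $B_{20}$ is \emph{flat, with densities $(\theta,\theta')$}, where $\theta>0$, if $g_k\to I$ uniformly, $\Lip(g_k)\to0$, and
\[
\mu_k\to\pi\theta H^m\llcorner P,\qquad\nu_k\to\pi\theta'H^m\llcorner P,\qquad L^{-1}|\nabla_yu_k|^2\to0\text{ in }L^1_{\loc}.
\]
It is \emph{even} if $g_k$ and $u_k$ are invariant under $(y,z^1,z^2)\mapsto(y,z^1,-z^2)$.
\end{defi}

\begin{prop}\label{flat}
Every flat sequence satisfies $\theta'\leq\theta$. If $\theta'=\theta$, then $\theta$ is an integer. If in addition the sequence is even, then $\theta$ is an even integer.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}(3) and (4), assuming Proposition \ref{flat}]
By Lemma \ref{potential}, $\nu=\pi\Theta'H^m\llcorner\Sigma$ for a bounded function $\Theta'\geq0$. By Section 4, on $\hat M$ we have
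\[
L^{-1}du_k\otimes du_k\dvol\to\psi\otimes\psi\dvol+(I-A)\hat\mu_s,
\]
and $I-A(p)$ vanishes on $T_p\Sigma$.

At almost every $p\in\Sigma$, choose coordinates with $g(p)=I$ and $T_p\Sigma=P$. If $p\in\partial M$, then $T_p\Sigma\subset T_p\partial M$, and we use Fermi coordinates. For almost every $p$, a slow rescaling at $p$ produces a flat sequence. Its densities are $(\Theta(p),\Theta'(p))$ if $p\notin\partial M$. If $p\in\partial M$, the sequence is even and has densities $(2\Theta(p),2\Theta'(p))$. So (3) and (4) follow from Proposition \ref{flat}.

Finally, suppose that $\mu_k(M)\leq\nu_k(M)+o(1)$. Then $\frac12\int_M|\psi|^2+\pi\|V\|(M)\leq\nu(M)$. By (3), this forces $\psi=0$ and $\Theta'=\Theta$ almost everywhere.
\end{proof}

In the rest of this section we fix a flat sequence. By Corollary \ref{dichotomy}, $Z_k\to P$.

\subsection{Good slices}
Fix $\zeta\in C_c^\infty(D_2)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $D_1$. Put
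\[
h_k(y)=L^{-1}\int\zeta(z)\,e\sqrt{\det g_k}\,dz .
\]

\begin{lemm}\label{good}
We have $h_k\to\pi\theta$ in $L^1(B^m_8)$. Moreover, there are $\gamma_k\to0$ and measurable sets $Y_k\subset B_2^m$ with $|B^m_2\setminus Y_k|\to0$ such that, for $y\in Y_k$ and $0<r\leq4$,
\begin{equation}\label{goodeq}
\mu_k(B^m_r(y)\times D_1)\leq(\pi\theta+\gamma_k)\omega_mr^m,\qquad\int_{B_r^m(y)\times D_1}|\nabla_yu_k|^2\leq\gamma_kLr^m .
\end{equation}
\end{lemm}
\begin{proof}
The first assertion is Allard's strong constancy lemma (\cite{allard86}), whose proof we recall. Take $X=(\zeta(z)Y(y),0)$ in \eqref{stress}. Since $L^{-1}|\nabla u_k||\nabla_yu_k|\to0$ in $L^1_{\loc}$ and $\Lip(g_k)\to0$, we get $\nabla h_k=\Div F_k+f_k$, with $F_k,f_k\to0$ in $L^1(B^m_{12})$.

Extend $F_k$ and $f_k$ by zero. The function $h'_k=\Delta^{-1}(\Div\Div F_k+\Div f_k)$ tends to zero in distributions. By the weak $(1,1)$ estimate for singular integrals, it also tends to zero locally in measure. The difference $h_k-h_k'$ is harmonic in $B^m_{12}$, so it tends to $\pi\theta$ locally uniformly. Thus $h_k\to\pi\theta$ both in measure and weakly. As $h_k\geq0$, the convergence holds in $L^1_{\loc}$.

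The second assertion follows from the Hardy-Littlewood maximal inequality, applied to $|h_k-\pi\theta|+L^{-1}\int_{D_1}|\nabla_yu_k|^2dz$.
\end{proof}

Now fix $\delta\in(0,1/2]$, and recall that $r_0=\ep^{1-\delta}$. The sets $Y_k$ do not depend on $\delta$.

\begin{lemm}\label{blowup}
Let $y_k\in Y_k$, $z_k\to0$, and $r_0\leq r_k\to0$. Rescale about $(y_k,z_k)$ by $r_k$, and let $\tilde\mu_k$ be $r_k^{-m}$ times the push-forward of $\mu_k$. Along a subsequence, $\tilde\mu_k\to dy\otimes\lambda$, where $\lambda$ is a measure on $\RR^2$ with $\lambda(\RR^2)\leq\pi\theta$. The rescaled sets $Z_k$ converge to $\RR^m\times F$, where $F$ is the set of atoms of $\lambda$.
\end{lemm}
\begin{proof}
Take $X=f\partial_{y^a}$ in \eqref{stress}. By \eqref{goodeq}, any limit of $\tilde\mu_k$ is invariant under translations in $y$. So it has the form $dy\otimes\lambda$, and the mass bound follows from \eqref{goodeq}.

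The rescaled sequence is controlled, and its energy measures are $\tilde\mu_k$ times factors in $[1,1/\delta]$. We may thus apply Corollary \ref{dichotomy}. If $(y,z)$ lies in the limit of the rescaled sets $Z_k$, the lower bound there shows that $z$ is an atom of $\lambda$. Conversely, if $z$ is an atom, then $dy\otimes\lambda$ is not absolutely continuous near any point $(y,z)$, so all these points lie in the limit.
\end{proof}

Write $Z_k(\bar y)=Z_k\cap(\overline B{}^m_{r_0}(\bar y)\times D_1)$.

\begin{lemm}\label{cone}
There are $\beta_k\to0$ such that the following hold for large $k$ and all $\bar y\in Y_k$.
\begin{enumerate}
\item[(1)] If $(y,z)\in Z_k\cap(B^m_4(\bar y)\times D_1)$, there is $(y',z')\in Z_k(\bar y)$ with $|z'-z|\leq\beta_k|y-\bar y|$.
\item[(2)] There are points $x_1,\dots,x_N\in Z_k(\bar y)$, with $1\leq N\leq C/\delta$ and mutual distances at least $2r_0$, such that the balls $B_{2r_0}(x_i)$ cover $Z_k(\bar y)$.
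\end{enumerate}
\end{lemm}
\begin{proof}
Let $(y,z)$ be as in (1), with $r=|y-\bar y|>r_0$. We claim that there is $(y',z')\in Z_k$ with $|y'-\bar y|\leq r/2$ and $|z'-z|\leq o(1)r$, uniformly in the choice of points. It suffices to check this along sequences. If $r$ stays away from zero, it holds because $Z_k\to P$. If $r\to0$, apply Lemma \ref{blowup} about $(\bar y,z)$ at scale $r$. The limit set contains a point of $P$, and so it contains the origin. This proves the claim, and iterating it proves (1).

By (1) and the convergence $Z_k\to P$, the set $Z_k(\bar y)$ is non-empty. Choose in it a maximal family of points with mutual distances at least $2r_0$. The balls $B_{r_0}(x_i)$ are disjoint and lie in $B^m_{2r_0}(\bar y)\times D_1$. By \eqref{lower}, each has $\mu_k$-measure at least $\eta\delta r_0^m/2$. So \eqref{goodeq} bounds $N$.
\end{proof}

\subsection{The main inequality}
For $y\in B^m_2$ and $0<r\leq1$, define
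\begin{gather*}
p_k(y,r)=\frac{\nu_k^\delta(B^m_r(y)\times D_1)}{\omega_mr^m},\qquad
q_k(x,r)=r^{-n}\int_{B_r(x)}|D_{x'-x}u_k|^2\,dx',\\
d_k(y,r)=\min\Big\{1,\ \sup\big\{q_k(x,r):\ x\in Z_k\cap(\overline B{}^m_{r/L}(y)\times D_1)\big\}\Big\},
\end{gather*}
where the supremum of the empty set is $0$. The function $d_k$ is upper semicontinuous and does not depend on $\delta$. Note that $q_k$ is not divided by $L$.

For $r\geq r_0$, Lemma \ref{potential}(1) bounds $p_k(y,r)$ by $C_\delta r^{-m}\mu_k(B^m_{2r}(y)\times D_1)$. Together with Lemma \ref{good}, this gives
\begin{equation}\label{equi}
p_k(y,r)\leq C_\delta\ \text{ for }y\in Y_k,\qquad\int_Ap_k(y,r)\,dy\leq C_\delta\big(|A|+o(1)\big),
\end{equation}
uniformly in $r\in[r_0,1]$ and in measurable $A\subset B_2^m$. Also $\nu_k^\delta\to\pi\theta'H^m\llcorner P$, by Lemma \ref{potential}(2). Hence, for each fixed ball $B\subset B^m_2$,
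\begin{equation}\label{mean}
\int_Bp_k(y,r)\,dy\to\pi\theta'|B|\quad\text{uniformly in }r\in[r_0,1].
\end{equation}

\begin{lemm}\label{key}
There is $c=c(n)>0$ such that
\[
\limsup_{k\to\infty}\ \sup_{y\in Y_k}\ \frac1L\int_{r_0}^1\big(p_k(y,r)+c\,d_k(y,r)\big)\frac{dr}r\leq\pi\theta .
\]
\end{lemm}
\begin{proof}
It suffices to take any sequence $\bar y=\bar y_k\in Y_k$ and prove the bound along a subsequence. Let $x_1,\dots,x_N$ be given by Lemma \ref{cone}(2), and let $z_i$ be the $z$-coordinate of $x_i$. We may assume that $N$ is independent of $k$, and that the ratio of any two of the numbers $1$, $r_0$, $|x_i-x_l|$ ($i\neq l$) converges in $[0,\infty]$.

Since $2r_0\leq|x_i-x_l|\to0$, there are scales
\[
1=R_0,\ R_1,\ \dots,\ R_J=r_0,\qquad R_{j+1}/R_j\to0,
\]
such that each $|x_i-x_l|$ is comparable to one of $R_1,\dots,R_J$. For $0\leq j<J$, the relation $|x_i-x_l|=O(R_{j+1})$ is an equivalence relation on the indices. Let $S_j$ consist of the smallest index in each class, so that $\{1\}=S_0\subset S_1\subset\cdots$. By Lemma \ref{cone}, there is a constant $C_0$ independent of $k$ such that
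\begin{equation}\label{near}
\min_{i\in S_j}|z-z_i|\leq\beta_k|y-\bar y|+C_0R_{j+1}\quad\text{for all }(y,z)\in Z_k\cap(B_4^m(\bar y)\times D_1).
\end{equation}

Fix a large $\Lambda$. Put $\mathcal I_j=[\Lambda R_{j+1},R_j/\Lambda]$ and $\bar I=I/(\omega_mL)$. We write $o_\Lambda(1)$ for quantities that vanish when we let first $k\to\infty$ and then $\Lambda\to\infty$.

\vskip 2mm\noindent\textbf{Step 1: Adding the monotonicity formulae.}
Let $1\leq j<J$ and $i\in S_{j-1}$. Apply Lemma \ref{blowup} about $(\bar y,z_i)$ at scale $R_j$. Since $r_0/R_j\to0$, we may assume that the points $x_l$ with $l\in S_j$ and $|x_l-x_i|=O(R_j)$ converge, after rescaling, to distinct points $(0,\zeta_l)$. As $k\to\infty$,
\[
\bar I(x_i,\Lambda R_j)\to\int\Big(1-\frac{|z|^2}{\Lambda^2}\Big)_+^{m/2}d\lambda,\qquad
\bar I(x_l,R_j/\Lambda)\to\int\big(1-\Lambda^2|z-\zeta_l|^2\big)_+^{m/2}d\lambda .
\]
As $\Lambda\to\infty$, these integrals tend to $\lambda(\RR^2)$ and $\lambda(\{\zeta_l\})$, respectively. Summing over $i$, we get
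\[
\sum_{l\in S_j}\bar I(x_l,R_j/\Lambda)\leq\sum_{i\in S_{j-1}}\bar I(x_i,\Lambda R_j)+o_\Lambda(1).
\]
At the largest scale we have $\bar I(x_1,1/\Lambda)\to\pi\theta$. Hence, by telescoping,
\[
\sum_{j=0}^{J-1}\sum_{i\in S_j}\big(\bar I(x_i,R_j/\Lambda)-\bar I(x_i,\Lambda R_{j+1})\big)\leq\pi\theta+o_\Lambda(1).
\]
Let $P_{ij}$ and $Q_{ij}$ be the two terms on the right of \eqref{monoeq} for the center $x_i$ and the interval of radii $\mathcal I_j$. Since $\Lip(g_k)\to0$ and $\bar I$ is bounded, we obtain
\begin{equation}\label{PQ}
\frac1{\omega_mL}\sum_{j=0}^{J-1}\sum_{i\in S_j}(P_{ij}+Q_{ij})\leq\pi\theta+o_\Lambda(1).
\end{equation}

\vskip 2mm\noindent\textbf{Step 2: The potential term.}
Put $\varsigma=1-(C_0+3)/\Lambda$, and let $t\in\mathcal I_j$. The measure $\nu_k^\delta$ is carried by the $r_0$-neighborhood of $Z_k$. By \eqref{near}, each point of this neighborhood in $B^m_{\varsigma t}(\bar y)\times D_1$ lies within
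\[
\varsigma t+2r_0+C_0R_{j+1}+2\beta_kt\leq(1-\Lambda^{-1}+2\beta_k)\,t
\]
of some $x_i$ with $i\in S_j$. For large $k$ it therefore lies in $\cB_t(x_i)$. It follows that
\begin{equation}\label{Pterm}
\sum_{i\in S_j}P_{ij}\geq\omega_m\varsigma^m\int_{\varsigma\mathcal I_j}p_k(\bar y,r)\frac{dr}r .
\end{equation}

\vskip 2mm\noindent\textbf{Step 3: The radial term.}
Let $4r\in\mathcal I_j$, and let $x$ be one of the points in the definition of $d_k(\bar y,r)$. By \eqref{near}, $|x-x_i|\leq2r/L+(C_0+1)R_{j+1}$ for some $i\in S_j$. So $B_r(x)\subset\cB_{4r}(x_i)$ when $\Lambda$ and $k$ are large. We have
\[
|D_{x'-x}u|^2\leq2|D_{x'-x_i}u|^2+C|x-x_i|^2e .
\]
We use \eqref{upper} for the last term, and also for the contribution of $\cB_{\Lambda R_{j+1}}(x_i)$. This gives
\[
q_k(x,r)\leq\frac{C(n)}{r^{n}}\int_{\cB_{4r}(x_i)\setminus\cB_{\Lambda R_{j+1}}(x_i)}|D_{x'-x_i}u|^2\dvol+C_\Lambda L\Big(\frac{R_{j+1}^2}{r^2}+\frac1{L^2}\Big).
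\]
Integrate over $r\in\frac14\mathcal I_j$ against $dr/r$. By Fubini's theorem, the first term contributes at most $C(n)Q_{ij}$. The minimum of $1$ and the second term contributes $O(\log L)$. Hence
\begin{equation}\label{Qterm}
\int_{\frac14\mathcal I_j}d_k(\bar y,r)\frac{dr}r\leq C(n)\sum_{i\in S_j}Q_{ij}+O(\log L).
\end{equation}

The parts of $[r_0,1]$ missed by the intervals in \eqref{Pterm} or \eqref{Qterm} have logarithmic length bounded independently of $k$. On them, $p_k$ and $d_k$ are bounded. The lemma now follows from \eqref{PQ}, \eqref{Pterm} and \eqref{Qterm}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}, Part 1: the inequality]
Integrate the bound of Lemma \ref{key} over $Y_k$. Using \eqref{equi}, \eqref{mean} and $d_k\leq1$, we get
\begin{equation}\label{averaged}
(1-\delta)\pi\theta'+\frac{c}{|B_2^m|}\limsup_{k\to\infty}\frac1L\int_{B_2^m}\int_{\ep^{1/2}}^1d_k(y,r)\frac{dr}r\,dy\leq\pi\theta .
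\end{equation}
Letting $\delta\to0$ gives $\theta'\leq\theta$.
\end{proof}

\subsection{The case of equality}
\begin{proof}[Proof of Proposition \ref{flat}, Part 2: integrality]
Suppose that $\theta'=\theta$. The second term in \eqref{averaged} does not depend on $\delta$, so it vanishes. From now on we take $\delta=1/2$.

Fix $s\in(0,1/4)$. Equip $B^m_1\times[\ep^s,\ep^{s/2}]$ with the probability measure proportional to $dy\,dr/r$. Let $\be_0=0$, and let $\be_1,\dots,\be_m$ be the standard basis of $\RR^m$. If $\gamma_k'\to0$ slowly enough, then the set of pairs $(y,r)$ satisfying
\begin{equation}\label{selected}
y+r\be_a\in Y_k\quad\text{and}\quad d_k(y+r\be_a,5r)\leq\gamma_k'\qquad\text{for }a=0,\dots,m
\end{equation}
has probability tending to $1$. This follows from Lemma \ref{good}, the vanishing just noted, and the translation invariance of $dy$. By \eqref{equi} and \eqref{mean}, the mean of $p_k$ over this set tends to $\pi\theta$. So we can choose pairs $(y_k,r_k)$ satisfying \eqref{selected} and
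\begin{equation}\label{pbig}
p_k(y_k,r_k)\geq\pi\theta-o(1).
\end{equation}

Take the points $x_i$ of Lemma \ref{cone}(2) for $\bar y=y_k$. Passing to a subsequence, assume that their number is constant and that all ratios $|x_i-x_l|/r_k$ converge in $[0,\infty]$. Group together the points at distance $o(r_k)$ from each other. Let $z_1,\dots,z_{N'}$ be the $z$-coordinates of one point from each group. There is $b\in(0,1/2)$ such that the $z_i$ are at mutual distances at least $4br_k$ for large $k$.

Now fix $i$, and rescale about $(y_k,z_i)$ by $r_k$. We mark rescaled objects with a tilde. By Lemmas \ref{blowup} and \ref{cone}, we may assume that $\tilde\mu_k\to dy\otimes\lambda_i$. The limit of $\tilde Z_k$ meets $\RR^m\times D_{2b}$ exactly in $P$.

\begin{claim*}
Along a subsequence, the degree of $\tilde u_k$ on $\{0\}\times\partial D_b$ is a fixed integer $\kappa_i$, and $\tilde\nu_k\to\pi\kappa_i^2H^m\llcorner P$ on $B_2^m\times D_b$.
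\end{claim*}
\begin{proof}[Proof of the claim]
For $a=0,\dots,m$, some points of $\tilde Z_k$ converge to $(\be_a,0)$. By Lemma \ref{cone}(1) with $\bar y=y_k+r_k\be_a$, we may take them to be rescalings of points of $Z_k(y_k+r_k\be_a)$. Call them $\xi_a$. Since $r_0\leq5r_k/L$, condition \eqref{selected} gives
\[
\int_{B_5(\xi_a)}|D_{x-\xi_a}\tilde u_k|^2\,dx\to0 .
\]
The integrand is invariant under affine changes of coordinates. After such changes, converging to the identity, we may assume that $\xi_0=0$, that $\xi_1,\dots,\xi_m\in P$, and that $\tilde g_k(0)=I$. Subtracting the case $a=0$ from the others shows that $D_{\xi_a}\tilde u_k\to0$ in $L^2(B_3)$. Since $\xi_a\to(\be_a,0)$, we conclude that
\begin{equation}\label{twodim}
\int_{B_3}|\nabla_y\tilde u_k|^2+|D_z\tilde u_k|^2\to0,\qquad\text{where }D_z=z^1\partial_{z^1}+z^2\partial_{z^2}.
\end{equation}

On $B_3$, both $|\tilde g_k-I|$ and $\Lip(\tilde g_k)$ are $O(\ep^{s/2})$, while the energy is $O(L)$. So \eqref{stress} holds with the Euclidean metric, up to an error $o(1)$. Let $0\leq\chi\in C^\infty_c(B_2^m)$. Let $f$ be smooth and non-increasing, equal to $1$ near $0$ and supported in $[0,b)$. For $X=\chi(y)f(|z|)(0,z)$, the Euclidean integrand in \eqref{stress} is
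\[
\chi f\,\big(2W+|\nabla_y\tilde u_k|^2\big)+\chi|z|f'e-\chi\frac{f'}{|z|}|D_z\tilde u_k|^2-f\,D_{\nabla\chi}\tilde u_k\cdot D_z\tilde u_k .
\]
By \eqref{twodim}, we arrive at the Pohozaev identity
\begin{equation}\label{pohozaev}
\int\chi f\,d\tilde\nu_k=\int\chi\,(-|z|f')\,e\,dx+o(1).
\end{equation}

The left-hand side is bounded, by Lemma \ref{potential}. Varying $\chi$ and $f$, we see that $e$ is bounded in $L^1_{\loc}(\Omega)$, where $\Omega=B_2^m\times(D_b\setminus\{0\})$. Lemma \ref{novortex}(2) with $a_k=1$ gives a closed and co-closed form $\psi$ on $\Omega$ such that $d\tilde\varphi_k\to\psi$ in $L^2_{\loc}$ and $e\to\frac12|\psi|^2$ in $L^1_{\loc}$.

Let $\alpha$ be the polar angle of $z$. By \eqref{twodim}, $\psi=\kappa\,d\alpha$ for some function $\kappa$. Since $\psi$ is closed, $\kappa$ depends only on $\alpha$. Since $\psi$ is co-closed, $\kappa$ is constant. Averaging the periods of $d\tilde\varphi_k$ over circles shows that the degrees converge to $\kappa$. So $\kappa=\kappa_i$ is an integer.

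The right-hand side of \eqref{pohozaev} therefore tends to
\[
\int\chi\,dy\int_0^b(-tf'(t))\frac{\kappa_i^2}{2t^2}\,2\pi t\,dt=\pi\kappa_i^2\int\chi\,dy .
\]
By Lemma \ref{potential}, any limit of $\tilde\nu_k$ on $B^m_2\times D_b$ is supported on $P$. The claim follows.
\end{proof}

Put $Q=\sum_i\kappa_i^2$. By Lemma \ref{cone}, the part of $\nu_k^\delta$ in $B^m_{r_k}(y_k)\times D_1$ is carried by the disjoint tubes $B^m_{r_k}(y_k)\times D_{br_k}(z_i)$. The claim and Lemma \ref{potential}(2) give $p_k(y_k,r_k)\to\pi Q$. By \eqref{pbig}, $\theta\leq Q$.

For a bound in the other direction, write $\lambda_i(\{0\})=\pi\theta_i>0$. Since the tubes are disjoint, \eqref{goodeq} gives $\sum_i\theta_i\leq\theta$. We may assume that $|\log(\ep_k/r_k)|/L_k\to1-s'$, where $s'\leq s$. A further slow rescaling of $\tilde u_k$ at the origin is then a flat sequence, with densities $(\theta_i/(1-s'),\kappa_i^2)$. Its tangential energy is negligible because of \eqref{goodeq}. By Part 1, $\kappa_i^2\leq\theta_i/(1-s)$. Summing over $i$, we conclude that
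\[
\theta\leq Q\leq\frac{\theta}{1-s}.
\]
Here $Q$ is an integer and $s$ is arbitrarily small. Hence $\theta$ is an integer.

Finally, suppose that the sequence is even. Then $Z_k$ is symmetric, so the reflection of each $z_i$ is within $o(r_k)$ of exactly one $z_l$. The reflection preserves $u_k$ and reverses the orientation of circles, so $\kappa_l=-\kappa_i$. In particular, $\kappa_i=0$ if $l=i$. Thus $Q$ is even, and so is $\theta$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Min-max solutions}

Put $t=\ep^{-2}$, and write
\[
\tilde E_\ep(u)=F_t(u)=\tfrac12\int_M|\nabla u|^2+t\,G(u),\qquad c(t)=c_\ep .
\]
Here $G\geq0$ is the integral of the modified potential, which is $C^2$ with bounded Hessian and grows quadratically. Thus the gradient of $F_t$ on $W^{1,2}(M;\CC)$ is globally Lipschitz, and is a compact perturbation of the identity. Sublevel sets are bounded, so the Palais-Smale condition holds. Testing with $(|u|-1)_+u/|u|$ shows that critical points satisfy $|u|\leq1$. Hence they solve \eqref{GL}.

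\begin{lemm}\label{struwelemma}
The function $c$ is non-decreasing and locally Lipschitz. If it is differentiable at $t$, then there is a solution $u$ of \eqref{GL} with $F_t(u)=c(t)$ and $G(u)\geq c'(t)$.
\end{lemm}
\begin{proof}
The first assertion holds because $F_t$ is non-decreasing in $t$ and $F_t/t$ is non-increasing.

Let $t_j=t-1/j$, and choose $h_j\in\Gamma$ with $\max F_{t_j}\circ h_j\leq c(t_j)+j^{-2}$. Let $\Phi_s$ be the negative gradient flow of $F_t$. It fixes the constants of modulus one, so $\Phi_1\circ h_j\in\Gamma$. Hence there is $v_j$ in the image of $h_j$ with $F_t(\Phi_1v_j)\geq c(t)$. Then
\[
c(t)\leq F_t(\Phi_1v_j)\leq F_t(v_j)=F_{t_j}(v_j)+\frac{G(v_j)}j\leq c(t_j)+\frac1{j^2}+\frac{G(v_j)}j .
\]
This gives $\liminf G(v_j)\geq c'(t)$. On the other hand, $G(v_j)\leq F_{t_j}(v_j)/t_j$ is bounded. So $F_t(v_j)\to c(t)$, and
\[
\int_0^1\|\nabla F_t(\Phi_sv_j)\|^2ds=F_t(v_j)-F_t(\Phi_1v_j)\to0 .
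\]
For suitable $s_j\in[0,1]$, the maps $\Phi_{s_j}v_j$ thus form a Palais-Smale sequence at level $c(t)$, and $\|\Phi_{s_j}v_j-v_j\|\to0$. A subsequence of $v_j$ therefore converges to a critical point with the required properties.
\end{proof}

For closed manifolds, the next lemma is \cite[Theorem 1.1]{stern1}. We follow the argument given there.

\begin{lemm}\label{bounds}
There is $C>0$ such that $C^{-1}|\log\ep|\leq c_\ep\leq C|\log\ep|$ for all small $\ep$.
\end{lemm}
\begin{proof}
Triangulate $M$ by a bi-Lipschitz map onto a Euclidean simplicial complex. Compose this map with a linear map to $\CC$ which has rank two on each $n$-simplex. The result is a Lipschitz map $f:M\to\CC$ such that the preimage of any disk of radius $r$ has volume at most $Cr^2$. With $v_\ep(z)=z/\sqrt{\ep^2+|z|^2}$, the maps
\[
h(w)=v_\ep\Big(f+\frac{w}{1-|w|}\Big),\qquad|w|<1,
\]
extend to an element of $\Gamma$. The energy density of $v_\ep(f+a)$ is at most $C/(\ep^2+|f+a|^2)$. Summing over dyadic annuli gives the upper bound.

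For the lower bound, restrict each $h\in\Gamma$ to a smooth closed ball in $M$. This can only decrease the min-max value, so we may assume that $M$ is such a ball. By degree theory, each $h\in\Gamma$ contains a map of mean zero. The Poincar\'e inequality then gives $c_\ep>0$.

By Lemma \ref{struwelemma}, for almost every $\ep$ there is a solution $u$ with energy $c_\ep$. Suppose that $u$ has no zero, so that $u=\rho e^{i\varphi}$ globally. Testing $\Div(\rho^2\nabla\varphi)=0$ with $\varphi$ shows that $\varphi$ is constant. Integrating the equation then gives $\int(1-\rho^2)\rho=0$. So $\rho\equiv1$, which contradicts $c_\ep>0$. Thus $u$ has a zero, and Theorem \ref{eta} gives the lower bound for almost every small $\ep$. By continuity it holds for all small $\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minmax}]
Regard the min-max value as a function $\mathbf c(L)=c(e^{2L})$ of $L=|\log\ep|$. At each point of differentiability, put
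\[
a(L)=\frac{L\,\mathbf c'(L)}{\mathbf c(L)},
\]
and let $u_\ep$ be the solution given by Lemma \ref{struwelemma}. Its measures \eqref{measures} satisfy
\begin{equation}\label{lowerpotential}
\nu_\ep(M)=2t\,G(u_\ep)\geq2t\,c'(t)=\mathbf c'(L)=a(L)\,\mu_\ep(M).
\end{equation}
By Lemma \ref{bounds}, Theorem \ref{main} applies to any sequence of these solutions with $\ep\to0$, and $\mu_\ep(M)$ is bounded away from zero. Conclusion (3) of that theorem and \eqref{lowerpotential} give
\begin{equation}\label{limsupa}
\limsup_{L\to\infty}a(L)\leq1 .
\end{equation}

On the other hand, by Lemma \ref{bounds} again,
\[
\int_1^S(1-a(L))\frac{dL}L=\log\frac{S}{\mathbf c(S)}+\log\mathbf c(1)
\]
is bounded as $S\to\infty$. Writing $|1-a|=(1-a)+2(a-1)_+$ and using \eqref{limsupa}, we find that
\[
\frac1{\log S}\int_1^S|1-a(L)|\frac{dL}L\to0 .
\]
So for each $\gamma>0$, the set of $\ep$ with $|1-a(|\log\ep|)|\leq\gamma$ has full density. Letting $\gamma$ tend to zero slowly with $\ep$, we obtain a set $\cE$ of full density along which $a(|\log\ep|)\to1$.

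For any sequence in $\cE$ tending to zero, \eqref{lowerpotential} now gives $\mu_k(M)\leq\nu_k(M)+o(1)$. By Theorem \ref{main}, along a subsequence $\psi=0$ and $V$ is integral and stationary with free boundary. Finally, $\pi\|V\|(M)=\lim c_{\ep_k}/|\log\ep_k|>0$.
\end{proof}

\section{An example}

In this section we prove Theorem \ref{example}. The intervals $[\kappa,\kappa^2)$, for integers $\kappa\geq2$, cover $[2,\infty)$. So we can write
\[
\theta=\kappa^2s+\kappa(1-s)
\]
with an integer $\kappa\geq1$ and $s\in[0,1)$. Let $N=\lceil L^3\ep^{-s}\rceil$, and let $(r,\alpha)$ be polar coordinates on $D$.

The group $T^m$ acts on $W^{1,2}(M;\CC)$ by
\[
(a\cdot u)(y,z)=e^{-i\kappa Na^1}u(y+a,e^{iNa^1}z).
\]
This action is linear and isometric, and it preserves $\tilde E_\ep$. Its fixed points are the maps $u(y,z)=e^{i\kappa Ny^1}v(e^{-iNy^1}z)$ with $v\in W^{1,2}(D;\CC)$. Let $u$ minimize $\tilde E_\ep$ among them. The gradient of $\tilde E_\ep$ at $u$ is itself a fixed point, so it vanishes. Hence $|u|\leq1$ and $u$ solves \eqref{GL}. Moreover,
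\[
E_\ep(u)=(2\pi)^mF(v),\qquad F(v)=\int_De_\ep(v)+\frac{N^2}2|\partial_\alpha v-i\kappa v|^2 .
\]

\begin{claim*}
We have $F(v)\leq\pi\theta L+o(L)$. For each fixed $t\in(0,1)$, we have $\int_{D_t}e_\ep(v)\geq\pi\theta L-o(L)$.
\end{claim*}
\begin{proof}
For the upper bound, put $r_1=1/(NL)$, so that $\log(1/r_1)=sL+o(L)$. Take the competitor which equals $e^{i\kappa\alpha}$ outside $D_{r_1}$. Inside, use the standard extension with $\kappa$ separate vortices of degree one, which has modulus at most $1$ and energy at most $\pi\kappa\log(r_1/\ep)+C$ (\cite{bbh}). The last term in $F$ vanishes outside $D_{r_1}$, and inside it contributes at most $CN^2r_1^2L=o(1)$. So
\[
F(v)\leq\pi\kappa^2\log(1/r_1)+\pi\kappa\log(r_1/\ep)+C=\pi\theta L+o(L).
\]

For the lower bound, put $R=L^2/N$. Then $R\to0$ and $\log(1/R)=sL+o(L)$. Write $v=v_\kappa(r)e^{i\kappa\alpha}+w$, where $w$ collects the other Fourier modes. Set
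\[
a(r)=\int_0^{2\pi}|w|^2+|\partial_\alpha w|^2\,d\alpha,\qquad b(r)=\int_0^{2\pi}(1-|v|^2)^2\,d\alpha .
\]
The upper bound gives $\int_0^1a\,r\,dr\leq CL/N^2$ and $\int_0^1b\,r\,dr\leq C\ep^2L$. Hence
\begin{equation}\label{ab}
\int_R^1(a+b)\frac{dr}r\leq CL^{-3}.
\end{equation}
By Parseval's identity, $1\geq|v_\kappa|^2\geq1-C(a+\sqrt b)$. Using \eqref{ab} and the Cauchy-Schwarz inequality, we get
\begin{equation}\label{outer}
\int_{D_t\setminus D_{2R}}e_\ep(v)\geq\pi\kappa^2\int_{2R}^t|v_\kappa|^2\frac{dr}r\geq\pi\kappa^2sL-o(L).
\end{equation}

It remains to treat $D_{2R}$. Put $\tilde v(z)=v(Rz)$ on $D_2$ and $\tilde\ep=\ep/R$. Then $|\log\tilde\ep|=(1-s)L+o(L)$, and the energy of $\tilde v$ is $O(|\log\tilde\ep|)$. We apply the theorem of Jerrard and Soner (\cite{js}). Along a subsequence, $\det D\tilde v$ converges in distributions to a finite sum $\pi\sum_id_i\delta_{a_i}$ with $d_i\in\ZZ$, and
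\[
\int_{D_2}e_{\tilde\ep}(\tilde v)\geq\Big(\pi\sum_i|d_i|-o(1)\Big)|\log\tilde\ep| .
\]
Let $\zeta\in C_c^\infty(D_2)$ be radial, with $0\leq\zeta\leq1$ and $\zeta=1$ on $D_1$. We have $\int_0^{2\pi}v\times\partial_\alpha v\,d\alpha=2\pi\kappa|v_\kappa|^2+O(a)$. So \eqref{ab} gives
\[
\int\zeta\det D\tilde v=-\frac12\int_1^2\zeta'(r)\int_0^{2\pi}\tilde v\times\partial_\alpha\tilde v\,d\alpha\,dr\to\pi\kappa .
\]
Thus $\sum_i|d_i|\geq\kappa$, and $\int_{D_{2R}}e_\ep(v)\geq\pi\kappa(1-s)L-o(L)$. Adding \eqref{outer} proves the claim.
\end{proof}

By the claim, the integrand of $F$, divided by $L$, converges to $\pi\theta\delta_0$. The energy density of $u$ at $(y,z)$ is this integrand evaluated at $e^{-iNy^1}z$. Hence, along any sequence $\ep_k\to0$,
\[
\mu_k\to\pi\theta H^m\llcorner(T^m\times\{0\}).
\]
This proves Theorem \ref{example}.

\end{document}
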